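\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{condition}{Condition}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{{\mathrm T}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}

\title{\bf Sharp Dimension Limits for Empirical Likelihood Estimation with High-Dimensional Estimating Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Empirical likelihood (EL) combines any fixed number of estimating equations efficiently. When the number $r$ of equations grows with the sample size $n$, the available theory stops at or before $r=o(n^{1/2})$. We determine the actual limit, for EL and for every generalized EL criterion. In smooth, light-tailed models with $o(n^{1/2})$ parameters, the unmodified EL estimator is efficient whenever $r=o(n^{3/4})$, and its likelihood ratio tests for the parameter are asymptotically chi-square. This rate is sharp, while exponential tilting and continuous updating fail at $n^{1/2}$. We then show that EL is the first step of a hierarchy governed by a universal power series $1-t+t^2-\frac43t^3+\frac53t^4-\cdots$. Suppose that linear combinations of the estimating functions have comparable moments. If $2m$ is the largest even degree through which the derivative of a criterion agrees with this series, its sharp limit is $n^{1-1/(2m+2)}$. In particular, one fixed concave criterion is efficient for $r\le n^{1-\delta}$, for every $\delta>0$, without moment selection, sample splitting or bias correction. With a penalty on the parameter, the results extend to sparse parameters of exponentially large dimension.
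\end{abstract}

\begin{quote}
\noindent{\sl Keywords}: Empirical likelihood; Estimating equations; Many moment conditions; Penalized likelihood; Semiparametric efficiency.

\noindent{\sl MSC2020 subject classifications}: Primary 62G20; secondary 62F12
\end{quote}

\section{Introduction}

Many statistical models are specified through unbiased estimating equations, often many more of them than there are parameters (Hansen, 1982). Every valid equation can only lower the efficiency bound, so one would like to use them all. Empirical likelihood (EL) is a natural way of doing so (Owen, 2001). With a fixed number of equations it attains the bound and gives chi-square likelihood ratios (Qin and Lawless, 1994). So do all generalized EL (GEL) methods, including exponential tilting (ET) and continuous updating (CU).

It has not been known how large the number $r$ of equations may be relative to the sample size $n$. The results of Donald, Imbens and Newey (2003), Newey and Windmeijer (2009), Leng and Tang (2012), Chang, Chen and Chen (2015), and Peng and Schick (2018) do not go beyond $r=o(n^{1/2})$. Chang, Tang and Zhu (2024) summarize the usual requirements as $r\ll n^{1/2}$ for consistency and $r\ll n^{1/3}$ for asymptotic normality.

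Our starting point is the work of Chang, Tang and Wu (2018), who identify this restriction as the main obstacle for high-dimensional EL. They work around it by penalizing the Lagrange multiplier, which selects $o(n^{1/2})$ equations from a possibly huge collection. Their estimator needs a bias correction, and they leave efficiency in high dimensions as an open problem. Other approaches project or regularize the equations under sparsity assumptions (Belloni et al., 2018; Chang et al., 2021), weight them using a separate subsample (Altonji and Segal, 1996), or rely on a linear instrumental variables structure (Bekker, 1994). None of them says whether EL itself stops working at $n^{1/2}$.

There is evidence on both sides. A generic estimator defined by $r$ smooth equations has a bias of order $r/n$ and does fail at $r\asymp n^{1/2}$ (Portnoy, 1988; Lin et al., 2024). Lin et al.\ reach about $n^{2/3}$ after a jackknife correction. On the other hand, Newey and Smith (2004), in the work closest to ours, found that for fixed $r$ the $n^{-1}$ term in the bias of EL lacks the components that grow with $r$. Their expansion does not control the later terms when $r$ diverges.

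In this paper we find the exact limit for every GEL criterion. To each criterion we attach an \emph{order} $m\in\{0,1,\ldots,\infty\}$, which is read off from its Taylor coefficients. The estimator is efficient when $r$ is of smaller order than the entry in the table below. Each exponent shown is sharp, already for bounded data and a scalar parameter.

\begin{center}
\begin{tabular}{lcc}\hline
Criterion & General models & Models with comparable moments\\
 & (Condition 3) & (Condition 5)\\ \hline
Order $0$ (ET, CU) & $n^{1/2}$ & $n^{1/2}$\\
Order $1$ (EL) & $n^{3/4}$ & $n^{3/4}$\\
Order $2\le m<\infty$ & $n^{3/4}$ & $n^{1-1/(2m+2)}$\\
Order $\infty$ & $n^{3/4}$ & every power of $n$ below one\\ \hline
\end{tabular}
\end{center}

Thus EL works far beyond $n^{1/2}$, and its higher-order advantage over ET and CU becomes a first-order one. Over the general class, which contains models with spline instruments, no GEL criterion does better than EL. Over the second class, which contains models with sub-Gaussian instruments, new criteria handle almost as many equations as observations. We also obtain an efficient penalized estimator of a sparse parameter throughout these ranges of $r$.

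The proofs use two tools. The first is a bound on all cumulants of all terms in the stochastic expansion of the estimator: the terms are indexed by trees, and every cycle formed when taking expectations costs a factor $r/n$. It rests on the formula of Leonov and Shiryaev (1959). Tree expansions are familiar from message passing (Bayati, Lelarge and Montanari, 2015), and high-order expansions in growing dimension have recently been controlled in other problems (Katsevich and Katsevich, 2026; Liu et al., 2026). The second tool is a leave-one-out calculation in the spirit of El Karoui et al.\ (2013). The idea of designing an objective function from such a calculation is due to Bean et al.\ (2013), who used it to minimize variance in regression.

Section 2 treats EL. Section 3 introduces the new criteria and their penalized versions. Section 4 gives the examples that establish sharpness, and Section 5 discusses what remains open. Proofs are in Section 6, and two lemmas are proved in the Supplementary Material at the end.

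\section{Empirical likelihood with many estimating equations}

\subsection{Setting and conditions}

We write $|\cdot|$ for the Euclidean norm of a vector and the operator norm of a matrix. The Frobenius and nuclear norms are $|\cdot|_F$ and $|\cdot|_*$, and $\|Y\|_q=(\E|Y|^q)^{1/q}$. Let $X,X_1,\ldots,X_n$ be independent and identically distributed. Expectation over $X$ alone is denoted by $P$, and the sample average by $P_n$. The model may change with $n$, but constants do not. A variable has \emph{bounded moments} if each of its $L^q$ norms is bounded uniformly in $n$.

The parameter $\theta_0\in\Theta\subset\R^p$ satisfies $Pg(\cdot;\theta_0)=0$, where $g(x;\theta)\in\R^r$. Put
\[
g=g(\cdot;\theta_0),\quad \dot g=\nabla_\theta g(\cdot;\theta_0),\quad \bar g=P_ng,\quad G=P\dot g,\quad J=G^\T G,\quad \kappa=r/n .
\]
The estimators below are invariant under nonsingular linear transformations of the estimating function. We assume that its covariance matrix is nonsingular, and normalize so that $P(gg^\T)=I$. The semiparametric efficiency bound is then $J^{-1}$ (Chamberlain, 1987).

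A \emph{criterion} is a fixed concave $C^\infty$ function $\rho$ on an open interval $\mathcal V\ni0$, with $\rho(0)=0$, $\rho'(0)=1$ and $\rho''(0)=-1$. We write $f=\rho'$ and $f_k=f^{(k)}(0)/k!$. The GEL estimator minimizes
\[
\ell(\theta)=\sup_\lambda P_n\,\rho\{\lambda^\T g(\cdot;\theta)\},
\]
where $\lambda$ ranges over the vectors with $\lambda^\T g(X_i;\theta)\in\mathcal V$ for all $i$. EL, ET and CU correspond to $f(t)=(1+t)^{-1}$, $e^{-t}$ and $1-t$. They have $f_2=1$, $1/2$ and $0$, respectively.

\begin{condition}
For some $\delta\in(0,1)$ and $c_0>0$, $p\le r\le n^{1-\delta}$ and the smallest eigenvalue of $J$ is at least $c_0$.
\end{condition}

\begin{condition}
The ball $|\theta-\theta_0|\le c_0$ lies in $\Theta$, and $g(x;\cdot)$ is $C^\infty$ on it. There are matrix functions $A(x)$ and $Z(x)$, and functions $B_j(x)\ge1$ with bounded moments, such that for all $j\ge0$, $u\in\R^r$ and $v_1,\ldots,v_j\in\R^p$,
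\[
|u^\T\nabla_\theta^jg(x;\theta)[v_1,\ldots,v_j]|\le B_j(x)\,|A(x)u|\prod_{l=1}^j|Z(x)v_l|
\quad\text{whenever } |Z(x)(\theta-\theta_0)|\le c_0 .
\]
Moreover, $|v|\le|Z(x)v|$, and $\|Z(X)v\|_q\le C_q|v|$ for every $q$.
\end{condition}

\begin{condition}
For every $q$ there are $C_q$ and $q'$ such that $\|\,|A(X)|_F\|_q\le C_qr^{1/2}$, and $\|A(X)P(A^\T\phi)\|_q\le C_q\|\phi(X)\|_{q'}$ for all vector functions $\phi$.
\end{condition}

To interpret these conditions, consider a regression with instruments $b(x)\in\R^r$ and regressors $\xi$, so that $g(x;\theta)=b(x)e(y,\xi^\T\theta)$ for a residual function $e$. We can take $A(x)=b(x)^\T$ and $|Z(x)v|^2=|v|^2+(\xi^\T v)^2$. Condition 2 then asks for moments of the linear forms in $\xi$, and of local envelopes of $e$ and its derivatives.

Condition 3 says that projection onto the instruments is stable. It holds for sub-exponential $b(X)$, with no independence between coordinates. By Schur's test it also holds if $\sup_x|b(x)|^2\le Cr$ and $\sup_x\E|b(x)^\T b(X)|\le C$. This covers piecewise polynomials and B-splines on regular partitions, provided that the instrument density and the conditional second moment of the residual are bounded above and away from zero. For B-splines one uses the exponential decay of inverses of band matrices (Demko, Moss and Smith, 1984).

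The next condition is used only to pass from a local to a global minimizer. It says that a bounded number of the equations already identify $\theta_0$.

\begin{condition}
The dimension $p$ is fixed, and $\Theta$ is convex with bounded diameter. For some matrix $U$ with a bounded number of columns, $\psi(x;\theta)=U^\T g(x;\theta)$ is $C^1$ in $\theta$, $\sup_\Theta(|\psi|+|\nabla_\theta\psi|)$ has bounded moments, and $|P\psi(\cdot;\theta)|\ge c_0|\theta-\theta_0|$ on $\Theta$.
\end{condition}

\subsection{Efficiency beyond the square root of the sample size}

Throughout, $\alpha$ denotes an arbitrary deterministic sequence of unit vectors in $\R^p$. We begin with an expansion that holds for every criterion.

\begin{proposition}\label{p1}
Assume Conditions {\rm1--3}. With probability tending to one, $\ell$ has a strict local minimizer $\widehat\theta$ such that
\begin{equation}\label{exp}
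\alpha^\T(\widehat\theta-\theta_0)=-\alpha^\T J^{-1}G^\T\bar g+\alpha^\T b_n+O_p(r^{1/2}/n),
\end{equation}
where the deterministic vector $b_n$ satisfies, in Euclidean norm,
\begin{equation}\label{b1}
b_n=(1-f_2)\,n^{-1}J^{-1}G^\T P(|g|^2g)+O(\kappa^2+p/n).
\end{equation}
If Condition {\rm4} also holds, $\widehat\theta$ is the unique global minimizer with probability tending to one.
\end{proposition}

The estimator $\widehat\theta$ comes from the only stationary point of the saddle problem in an explicit neighborhood of $(\theta_0,0)$; see Lemma \ref{l2}. The remainder in (\ref{exp}) is always $o_p(n^{-1/2})$, so the only possible obstacle to efficiency is the bias $b_n$. The leading term of (\ref{b1}) is the one found by Newey and Smith (2004). What is new is the control of all the other terms for $r$ as large as $n^{1-\delta}$.

We call $\widehat\theta$ \emph{efficient} if $n^{1/2}\alpha^\T(\widehat\theta-\theta_0+J^{-1}G^\T\bar g)\to0$ in probability for all $\alpha$. For a $k\times p$ matrix $L$ with orthonormal rows and $k$ fixed, let $\widehat\theta_L$ be the estimator of Proposition \ref{p1} in the submodel $L\theta=L\theta_0$.

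\begin{theorem}\label{t1}
Assume Conditions {\rm1--3} and $f_2=1$, as is the case for EL. If $p=o(n^{1/2})$ and $r=o(n^{3/4})$, then $\widehat\theta$ is efficient, and
\begin{equation}\label{lim}
\frac{n^{1/2}\alpha^\T(\widehat\theta-\theta_0)}{(\alpha^\T J^{-1}\alpha)^{1/2}}\xrightarrow{d}N(0,1),
\qquad 2n\{\ell(\widehat\theta_L)-\ell(\widehat\theta)\}\xrightarrow{d}\chi^2_k .
\end{equation}
\end{theorem}

Hence the estimator and the parameter tests of Qin and Lawless (1994) remain valid in this range with no modification.

\section{A new generalized empirical likelihood}

\subsection{The order of a criterion}

The EL criterion cancels the bias of order $\kappa$. We now ask whether another criterion can cancel the higher powers too. This is possible under the following strengthening of Condition 3.

\begin{condition}
For every $q$, $\|A(X)u\|_q\le C_q|u|$ for all $u\in\R^r$.
\end{condition}

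Condition 5 implies Condition 3, by Minkowski's inequality and because it gives $|P(A^\T\phi)|\le C\|\phi\|_2$.

The construction is motivated by the weight $f\{\lambda^\T g(X_i)\}$ that GEL gives to one observation. Let $z$ be the value of $\lambda^\T g(X_i)$ when $\lambda$ is computed without $X_i$, and let $h\approx|g(X_i)|^2/n$ be the leverage. The weight is close to the solution $W=W(z,h)$ of
\begin{equation}\label{W}
W=f(z+hW),\qquad W(0,0)=1 .
\end{equation}
Ideally $z$ behaves like $N(0,h)$. For this to be self-consistent and free of bias, two identities should hold at every leverage: the mean weight should be one, and the information identity $\E W^2=-\E\,\partial_zW$ should hold. Accordingly, using the Taylor series of $W$ and $z\sim N(0,h)$, we define two formal power series in $h$:
\[
D_1(h)=\E W(z,h)-1,\qquad D_2(h)=\E\{\partial_zW(z,h)+W(z,h)^2\}.
\]

\begin{proposition}\label{p2}
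Exactly one formal series $f^*(t)=1-t+\sum_{k\ge2}f_k^*t^k$ gives $D_1=D_2=0$. It begins
\[
f^*(t)=1-t+t^2-\tfrac43t^3+\tfrac53t^4+\cdots .
\]
Define the {\rm order} of a criterion as the largest $m\in\{0,1,\ldots,\infty\}$ such that $f_k=f_k^*$ for all $k\le2m$. If the order is at least $m$, with $m$ finite, then
\begin{equation}\label{a12}
D_1(h)=a_1h^{m+1}+O(h^{m+2}),\qquad D_2(h)=a_2h^m+O(h^{m+1}),
\end{equation}
where $a_2=0$ if $m=0$. The order equals $m$ if and only if $(a_1,a_2)\ne(0,0)$. Criteria of every order, including $\infty$, exist.
\end{proposition}

ET and CU have order zero. EL has order one, with $(a_1,a_2)=(-1,1)$. A simple criterion of order at least two is
\begin{equation}\label{rho2}
\rho(t)=\int_0^t\frac{ds}{1+s+s^3/3},
\end{equation}
on the interval where the denominator is positive. Like EL, it gives positive weights and a concave inner problem.

Let $h_0=|g|^2/n$, $\Xi=P(h_0^mgg^\T)$ and $\gamma_m=1-1/(2m+2)$.

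\begin{theorem}\label{t2}
Assume Conditions {\rm1, 2} and {\rm5}, and let $\rho$ have order at least $m$, with $m$ finite. Then
\begin{equation}\label{bm}
\begin{split}
b_n={}&-J^{-1}\Big[a_1G^\T P(h_0^{m+1}g)+\frac{a_2}{n}\,G^\T P\{(g^\T\Xi g)g\}+\frac{a_2}{n}\,P\{\dot g^\T(h_0^mI-\Xi)g\}\Big]\\
&+O(\kappa^{m+2}+p/n+r^{1/2}/n),
\end{split}
\end{equation}
and the term in square brackets is $O(\kappa^{m+1})$. If $p=o(n^{1/2})$ and $r=o(n^{\gamma_m})$, then $\widehat\theta$ is efficient and {\rm(\ref{lim})} holds. For a criterion of infinite order, these conclusions hold whenever $p=o(n^{1/2})$, whatever the value of $\delta$ in Condition {\rm1}.
\end{theorem}

For example, the cubic term in (\ref{rho2}) extends the range from $o(n^{3/4})$ to $o(n^{5/6})$. A criterion of infinite order depends neither on the model nor on $n$, $r$ or $\delta$.

\subsection{Sparse model parameter}

Now let $p$ be unrestricted, and let $\theta_0$ have unknown support $\cS$ of size $s$. Consider
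\begin{equation}\label{pen}
\ell(\theta)+\sum_{k=1}^p\mathcal P_\pi(|\theta_k|),
\end{equation}
where $\mathcal P_\pi(0)=0$, the right derivative of $\mathcal P_\pi$ at zero is $\pi$, and $\mathcal P_\pi$ is constant on $[c_1\pi,\infty)$ for a fixed $c_1$. The SCAD penalty (Fan and Li, 2001) is an example. We call $\{\theta:\theta_{\cS^c}=0\}$ the oracle submodel.

\begin{condition}
The function $g(x;\cdot)$ is $C^1$ on a neighborhood in $\R^p$ of the ball of Condition 2 for the oracle submodel. For $k\notin\cS$ and the values of $\theta$ covered by that condition, $|u^\T\partial g(x;\theta)/\partial\theta_k|\le F_k(x)|A(x)u|$, where $\max_{k\notin\cS}P_nF_k^2=O_p(1)$.
\end{condition}

By Bernstein's inequality, the last requirement holds if the $F_k(X)$ are uniformly sub-Gaussian and $\log p=o(n)$.

\begin{theorem}\label{t3}
Suppose that the oracle submodel satisfies the conditions for efficiency in Theorem {\rm\ref{t1}} or Theorem {\rm\ref{t2}}, with $s$ in place of $p$, and that Condition {\rm6} holds. If $(r/n)^{1/2}=o(\pi)$ and $\pi=o(\min_{k\in\cS}|\theta_{0,k}|)$, then with probability tending to one {\rm(\ref{pen})} has a strict local minimizer whose support is $\cS$ and whose nonzero part is the efficient estimator of the oracle submodel.
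\end{theorem}

Proposition 2 of Chang, Tang and Wu (2018) gives a sparse and consistent local minimizer when $r=o(n^{1/2})$, under weaker moment and smoothness assumptions. Theorem \ref{t3} gives oracle efficiency for $s=o(n^{1/2})$, with $r=o(n^{3/4})$ for penalized EL and $r\le n^{1-\delta}$ for a criterion of infinite order.

\section{Examples showing that the limits are sharp}

All three examples have $\theta_0=0$ and $J=I$. In the first two, $\Theta=[-1,1]$, the parameter is the mean of a symmetric random sign $\eta$, and the other $r-1$ equations carry auxiliary information. Efficiency there means $\widehat\theta-\bar\eta=o_p(n^{-1/2})$.

\paragraph{Example 1.} Let $\eta,e_2,\ldots,e_r$ be independent symmetric signs, fix $\tau\in(0,1)$, and put
\[
g(X;\theta)=\big(\eta-\theta,\ (1+\tau\eta)^{1/2}e_2,\ \ldots,\ (1+\tau\eta)^{1/2}e_r\big)^\T .
\]
Conditions 2, 4 and 5 hold with $Z=1$ and $|A(x)u|^2=u_1^2+(u^\T g)^2$, by Khintchine's inequality.

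\paragraph{Example 2.} Let $Y=0$ if $\eta=-1$. Given $\eta=1$, let $Y$ equal $2$ with probability $1/3$ and $-1$ otherwise. Then $\E Y=\E\eta Y=0$ and $\E Y^2=\E Y^3=1$. Let $V$ be uniform on $\{2,\ldots,r\}$ and independent of $(\eta,Y)$. The first estimating function is $\eta-\theta$, and for $j\ge2$ the $j$th is $(r-1)^{1/2}Y1\{V=j\}$. Conditions 2--4 hold with $Z=1$ and $A(x)u=(u_1,(r-1)^{1/2}u_V)^\T$. Indeed, the operator in Condition 3 then consists of an expectation and a conditional expectation given $V$.

\paragraph{Example 3.} Let $r=p$, $X\sim N(0,I)$ and $g(X;\theta)=X-\theta+(\sum_{j\ge2}\theta_j^2,0,\ldots,0)^\T$. Conditions 2 and 5 hold with $Z=I$ and $|A(x)u|^2=|u|^2+(u^\T x)^2$.

\begin{theorem}\label{t4}
Let $r\le n^{1-\delta}$ and $c>0$.
\begin{enumerate}
\item[{\rm(i)}] If $\rho$ has finite order $m$ and $r\ge cn^{\gamma_m}$, then in Example {\rm1}, $\widehat\theta-\bar\eta=\kappa^{m+1}\{c_\rho(\tau)+o_p(1)\}$ for a polynomial $c_\rho$ that is not identically zero. For EL, $c_\rho(\tau)=-\tau(1-\tau^2)$. For order zero, $c_\rho(\tau)=(f_2-1)\tau$.
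\item[{\rm(ii)}] If $\rho$ has order at least two and $r\ge cn^{3/4}$, then in Example {\rm2}, $\widehat\theta-\bar\eta=-\kappa^2\{1/3+o_p(1)\}$.
\item[{\rm(iii)}] If $p\ge cn^{1/2}$, then in Example {\rm3}, for every $\rho$, the first coordinate of $\widehat\theta-\bar X$ is $(p/n)\{1+o_p(1)\}$.
\end{enumerate}
In each case, taking $c_\rho(\tau)\neq0$ in {\rm(i)}, $\widehat\theta$ is not efficient and the normal limit in {\rm(\ref{lim})} fails.
\end{theorem}

Theorems \ref{t1}, \ref{t2} and \ref{t4} together give the table in Section 1. The differences are large. With $r\asymp n^{4/5}$ in Example 1, the estimation error has order $n^{-1/5}$ for ET and CU, $n^{-2/5}$ for EL, and $n^{-1/2}$ for the criterion (\ref{rho2}).

\section{Discussion}

The number of equations that a GEL method can use is decided by the Taylor coefficients of its criterion. The familiar limit $n^{1/2}$ is real for ET and CU, but not for EL, and under Condition 5 it can be moved to any power of $n$ below one.

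Our assumptions have limits. We require moments and derivatives of all orders and strong identification, and the thresholds may be lower under heavy tails. When $p$ diverges, the results concern a local minimizer. We also do not treat $r$ of order $n$ or larger, for which some selection or regularization of the equations remains necessary in this framework. It would be useful to know whether a penalty on the multiplier, as in Chang, Tang and Wu (2018), can be designed to retain $n^{1-\delta}$ equations while preserving the cancellations found here.

\section{Proofs}

An event holds with high probability (w.h.p.) if its complement has probability $O(n^{-D})$ for every $D$. We write $Y\prec a$, or $Y=O_\prec(a)$, if $|Y|\le n^ca$ w.h.p.\ for every $c>0$. Suppose that $1/a$ and all $L^q$ norms of $Y$ are at most of a fixed polynomial order in $n$. Then $Y\prec a$ is equivalent to $\|Y\|_q=O(n^ca)$ for all $q$ and $c>0$, so it is preserved by conditional expectation. We take expectations of $\prec$ bounds only in this situation. In expressions under $P$ or $P_n$, statistics such as $\bar g$ are held fixed.

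\subsection{Proof of Proposition \ref{p1}}

Let $\cA(x)=\mathrm{diag}\{Z(x),A(x)\}$. For $b=(v,u)\in\R^{p+r}$, put $|b|_x=|\cA(x)b|$ and $\|b\|_{(q)}=\|\cA(X)b\|_q$. For $q\ge4$ and a standard normal vector $\xi\in\R^{p+r}$, Conditions 2 and 3 give
\begin{equation}\label{basic}
|b|\le C\|b\|_{(4)},\qquad \|P(\cA^\T\phi)\|_{(q)}\le C\|\phi\|_{q'},\qquad \E\|\xi\|_{(q)}^q\le Cr^{q/2}.
\end{equation}
The first bound uses $|u|^2=P(u^\T g)^2\le P(B_0^2|Au|^2)$. The last uses $\|\,|\cA|_F\|_q\le Cr^{1/2}$.

A \emph{local form} is a measurable family $T(x)$ of multilinear forms on $\R^{p+r}$ such that
\[
|T(x)[b_1,\ldots,b_k]|\le B(x)\prod_{l}|b_l|_x
\]
for some $B$ with bounded moments. A deterministic matrix is \emph{tame} if it and its transpose are bounded operators for each norm $\|\cdot\|_{(q)}$, $q\ge4$, uniformly in $n$. Vectors in $\R^p$ and $\R^r$ are regarded as vectors in $\R^{p+r}$, and the two coordinate projections are tame.

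A \emph{tree statistic} is built on a fixed finite tree. Each vertex carries a tensor $PT$ or $(P_n-P)T$, where $T$ is a local form. Each edge contracts one index of each endpoint through a tame matrix. The remaining indices are free, and may also be multiplied by tame matrices. The \emph{degree} is the number of vertices that carry $P_n-P$. A tame matrix counts as a tree statistic of degree zero.

A \emph{tree sum} is a linear combination of boundedly many tree statistics with bounded coefficients. Contracting two tree sums along one index gives a tree sum. So does inserting vector-valued tree sums into $P_nT=PT+(P_n-P)T$. A statistic $Y$ is \emph{expandable} if for every $D$ there is a tree sum $\widetilde Y$ with $Y-\widetilde Y\prec n^{-D}$.

\begin{lemma}\label{l1}
Assume Conditions {\rm1--3}.

{\rm(i)} Let $Y_1,\ldots,Y_k$ be tree statistics of total degree $\nu$, with deterministic vectors $b_l$ inserted in all free indices. For some $q$, their joint cumulant satisfies
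\[
|\mathrm{cum}(Y_1,\ldots,Y_k)|\le Cn^{1-k}\kappa^{(\lceil\nu/2\rceil-k+1)_+}\prod_l\|b_l\|_{(q)} .
\]

{\rm(ii)} A vector-valued tree statistic $Y$ of degree $\nu$ satisfies $\|Y\|_q\le C_q\kappa^{\nu/2}$ for all $q$, and $\max_i|Y|_{X_i}\prec\kappa^{\nu/2}$. A matrix-valued one satisfies $|Y|\prec\kappa^{\nu/2}$.
\end{lemma}

For $\beta=(v,\lambda)$, let $M_n(\beta)=P_n\rho\{\lambda^\T g(\cdot;\theta_0+v)\}$. Its expected Hessian at zero, and the inverse of that matrix, are
\[
H=\begin{pmatrix}0&G^\T\\ G&-I\end{pmatrix},\qquad
H^{-1}=\begin{pmatrix}J^{-1}&J^{-1}G^\T\\ GJ^{-1}&GJ^{-1}G^\T-I\end{pmatrix}.
\]
By Condition 2, $\dot gv=A^\T\phi$ with $|\phi|\le B_1|Zv|$. Hence (\ref{basic}) gives $\|(v,Gv)\|_{(q)}\le C|v|$ and $|G|\le C$, and it follows that $H^{-1}$ is tame. Define the convex set $\cB=\{\beta:\max_i|\beta|_{X_i}\le n^{-\delta/8}\}$.

\begin{lemma}\label{l2}
Assume Conditions {\rm1--3}.

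{\rm(i)} $\sup_{\beta\in\cB}|\nabla^2M_n(\beta)-H|\prec n^{-\delta/8}$.

{\rm(ii)} W.h.p., $\nabla M_n$ has exactly one zero $\widehat\beta=(\widehat\theta-\theta_0,\widehat\lambda)$ in $\cB$, and $\nabla_\lambda M_n$ has exactly one zero of the form $\widehat\beta_0=(0,\widehat\lambda_0)$ in $\cB$. Both are expandable, with no terms of degree zero. The part of $\widehat\beta$ of degree one is $-H^{-1}(0,\bar g)$. The parts of $\widehat\lambda_0$ of degrees one and two are $\bar g$ and
\[
\lambda_2=-\{(P_n-P)gg^\T\}\bar g+f_2P\{(g^\T\bar g)^2g\}.
\]

{\rm(iii)} The score $S=P_n\{f(g^\T\widehat\lambda_0)\dot g^\T\widehat\lambda_0\}$ is expandable, by substitution into the Taylor series of $f$. The inverses of $\bar H=\int_0^1\nabla^2M_n\{\widehat\beta_0+t(\widehat\beta-\widehat\beta_0)\}dt$ and of $-\nabla_\lambda^2M_n(\widehat\beta_0)$ are expandable. Their parts of degree zero are $H^{-1}$ and $I$.
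\end{lemma}

\emph{Local minimality.} By concavity in $\lambda$, $\ell(\widehat\theta)=M_n(\widehat\beta)$. Also $(v,Gv)^\T H(v,Gv)=v^\T Jv$. By Lemma \ref{l2}(i), w.h.p.,
\begin{equation}\label{saddle}
\ell(\widehat\theta+v)\ge M_n\{\widehat\beta+(v,Gv)\}\ge\ell(\widehat\theta)+c_0|v|^2/4
\quad\text{whenever }\widehat\beta+(v,Gv)\in\cB .
\end{equation}
Since $\max_i|\widehat\beta|_{X_i}\prec\kappa^{1/2}$, the point $\widehat\beta$ is interior to $\cB$. So $\widehat\theta$ is a strict local minimizer.

\emph{The expansion.} Let $K$ be the upper left $p\times p$ block of $\bar H^{-1}$. From $\nabla M_n(\widehat\beta_0)=(S,0)$ we get $\widehat\theta-\theta_0=-KS$. Take tree sums $\widetilde v$, $\widetilde K$ and $\widetilde S$ that approximate $\widehat\theta-\theta_0$, $K$ and $S$ within $O_\prec(n^{-10})$. Define $b_n=\E\widetilde v$ and $s_n=\E\widetilde S$. The part of $\widetilde v$ of degree one is $-J^{-1}G^\T\bar g$, which has mean zero. By Lemma \ref{l1}(i) with $k=2$ and $\nu\ge4$, every other term of $\alpha^\T\widetilde v$ has variance $O(\kappa/n)$. This proves (\ref{exp}).

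Lemma \ref{l1}(i) also gives $|s_n|=O(\kappa)$, $|\E\widetilde K-J^{-1}|=O(\kappa)$, and $|\mathrm{cov}\{(\alpha^\T\widetilde K)_j,\widetilde S_j\}|\le C/n$ for each $j\le p$. Therefore
\begin{equation}\label{bs}
b_n=-\{J^{-1}+O(\kappa)\}s_n+O(p/n).
\end{equation}
The parts of $\widetilde S$ of degrees one and two are $G^\T\bar g$ and
\[
G^\T\lambda_2+(P_n\dot g-G)^\T\bar g-P(\dot g^\T\bar g\bar g^\T g).
\]
The means of the last two terms are $P(\dot g^\T g)/n$ and its negative, while $\E\lambda_2=(f_2-1)P(|g|^2g)/n$. Terms of degree three or more have mean $O(\kappa^2)$. Now (\ref{bs}) gives (\ref{b1}).

\emph{Global minimality.} Assume Condition 4 and put $t_n=n^{-\delta/4}$. As $p$ is fixed, $\max_i\sup_{|v|\le1}|(v,Gv)|_{X_i}\prec1$. Thus (\ref{saddle}) covers all $\theta$ with $|\theta-\theta_0|\le t_n$.

For any other $\theta$, take $\lambda=\epsilon t_nUP\psi(\cdot;\theta)/|P\psi(\cdot;\theta)|$ with a small constant $\epsilon>0$. Then $\lambda^\T g(X_i;\theta)\prec t_n$ uniformly in $i$ and $\theta$. The maximal inequality for Lipschitz parametric classes gives $\sup_\Theta|(P_n-P)\psi|=O_p(n^{-1/2})$ (van der Vaart, 1998, Example 19.7 and Corollary 19.35). Since $\rho(t)\ge t-t^2$ near zero, with probability tending to one and uniformly over these $\theta$,
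\[
\ell(\theta)\ge\epsilon t_n\{c_0t_n-O_p(n^{-1/2})\}-C\epsilon^2t_n^2\ge\epsilon c_0n^{-\delta/2}/2 .
\]
This exceeds $\ell(\widehat\theta)=\bar g^\T\widehat\lambda+O(|\widehat\beta|^2)\prec\kappa\le n^{-\delta}$. \hfill$\Box$

\subsection{Proof of Theorem \ref{t1}}

By (\ref{b1}), $|b_n|=o(n^{-1/2})$, so $\widehat\theta$ is efficient. We show that efficiency implies (\ref{lim}), for any criterion. The variable $\alpha^\T J^{-1}G^\T g$ has bounded moments, and its variance $\alpha^\T J^{-1}\alpha$ is bounded away from zero. Lyapunov's theorem gives the normal limit.

The submodel $L\theta=L\theta_0$ satisfies Conditions 1--3 in orthonormal coordinates. Its stationary point $\widehat\beta_L$, which is $\widehat\beta_0$ if $k=p$, lies in $\cB$ and has $\nabla M_n(\widehat\beta_L)=(L^\T y,0)$ for some $y\in\R^k$. By Lemma \ref{l2}(i),
\[
d:=\widehat\beta_L-\widehat\beta=\{H^{-1}+o_p(1)\}(L^\T y,0).
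\]
Applying $L$ to the first block gives $-L(\widehat\theta-\theta_0)=\{\Omega+o_p(1)\}y$, where $\Omega=LJ^{-1}L^\T$. Thus $|y|+|d|=O_p(n^{-1/2})$. Expanding $M_n$ at its stationary point $\widehat\beta$,
\[
2n\{\ell(\widehat\theta_L)-\ell(\widehat\theta)\}=nd^\T Hd+o_p(1)=n(\widehat\theta-\theta_0)^\T L^\T\Omega^{-1}L(\widehat\theta-\theta_0)+o_p(1).
\]
The normal limit and the Cram\'er--Wold device complete the proof. \hfill$\Box$

\subsection{Proof of Proposition \ref{p2}}

Give $z$ weight one and $h$ weight two. By induction in (\ref{W}), the part of $W$ of weight $k$ is $f_kz^k$ plus terms that involve only $f_1,\ldots,f_{k-1}$. Hence for $k\ge1$ the coefficients of $h^k$ in $D_1$ and $D_2$ are, respectively,
\[
(2k-1)!!\,f_{2k}+\text{a polynomial in }f_1,\ldots,f_{2k-1},
\]
\[
(2k+1)!!\,f_{2k+1}+\text{a polynomial in }f_1,\ldots,f_{2k}.
\]
Both constant terms vanish. Setting these coefficients to zero determines $f_2^*,f_3^*,\ldots$ one after another. This triangular structure also gives (\ref{a12}), and shows that $a_1=a_2=0$ exactly when the agreement with $f^*$ extends through degree $2m+2$.

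From (\ref{W}), $W=f+h(f^2)'/2+h^2(f^3)''/6+O(h^3)$, with all functions evaluated at $z$. Taking expectations,
\[
D_1=(f_2-1)h+(3f_4+3f_3-2f_2+1)h^2+O(h^3),\qquad D_2=(3f_3+4f_2)h+O(h^2).
\]
This yields the stated coefficients. Finally, by Borel's lemma every formal power series is the Taylor series of a $C^\infty$ function $f$. If $f'(0)=-1$, the primitive of $f$ is concave on an interval around zero, which we take as $\mathcal V$. \hfill$\Box$

\subsection{Proof of Theorem \ref{t2}}

By (\ref{bs}) it suffices to evaluate $s_n$. Put $\varepsilon=r^{1/2}/n$ and $\zeta=\kappa n^{-1/2}$. Then $\varepsilon^2=\kappa/n$ and $\zeta=\kappa^{1/2}\varepsilon$, so a quantity that is $O_\prec(\zeta)$ has $L^q$ norm $O(\varepsilon)$. Under Condition 5, $\|b\|_{(q)}\le C|b|$. By H\"older's inequality and the singular value decomposition, for unit vectors $u,v$, a matrix $N$ and a scalar function $\phi$,
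\begin{equation}\label{facts}
\begin{gathered}
\|u^\T g\|_q+\|u^\T\dot gv\|_q\le C,\qquad \|g^\T Ng\|_q+\|v^\T\dot g^\T Ng\|_q\le C|N|_*,\\
|P(\phi g)|+|P(\phi\dot g)|+|P(\phi gg^\T)|\le C\|\phi\|_2 .
\end{gathered}
\end{equation}

Write $g_i=g(X_i)$, $x=g_n$ and $w=f(x^\T\widehat\lambda_0)$. W.h.p., $\widehat\lambda_0$ exists, has norm at most one, and all $g_i^\T\widehat\lambda_0$ lie in a fixed compact neighborhood of zero in $\mathcal V$. This event is invariant under permutations of the sample. Outside it we set $w=0$ and $\widehat\lambda_0=0$. Exchangeability and the equation $\sum_if(g_i^\T\widehat\lambda_0)g_i=0$ give
\begin{equation}\label{exch}
\E(wx)=0,\qquad \E(w\widehat\lambda_0x^\T)=0,\qquad s_n=\E\{w\,\dot g(X_n)^\T\widehat\lambda_0\}+O(n^{-9}).
\end{equation}

\emph{Step 1: removing one observation.} Let $\Psi(l)=n^{-1}\sum_{i<n}f(g_i^\T l)g_i$. Lemma \ref{l2}, applied to $X_1,\ldots,X_{n-1}$, provides tree sums $\lambda$ and $R=R^\T$ in these observations such that $\Psi(\lambda)\prec n^{-10}$ and $I+\nabla\Psi(\lambda)R\prec n^{-10}$. Put $\mu=\E\lambda$, $\Sigma=\mathrm{cov}(\lambda)$ and $Q=\E R/n$. By Lemma \ref{l1}(i), for unit vectors $u_j$,
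\begin{equation}\label{cum}
\begin{gathered}
|\mu|+|nQ-I|\le C\kappa,\qquad |\mathrm{cum}(u_1^\T\lambda,\ldots,u_k^\T\lambda)|\le Cn^{1-k},\\
\|u_1^\T(R-nQ)u_2\|_q\le Cn^{-1/2}.
\end{gathered}
\end{equation}
In particular $|\Sigma|\le C/n$.

Let $\lambda^\circ=\lambda+wRx/n$. Since $x$ is independent of $Rg_i$ for $i<n$, and $|Rg_i|\prec r^{1/2}$, we have $\max_{i<n}|g_i^\T Rx|/n\prec\varepsilon$. Taylor's formula gives
\[
\Psi(\lambda^\circ)=-wx/n+n^{-1}\sum_{i<n}e_ig_i+O_\prec(n^{-9}),\qquad \max_i|e_i|\prec\varepsilon^2 .
\]
The middle term has norm at most $\max_i|e_i|\,|P_ngg^\T|^{1/2}\prec\varepsilon^2$. On the other hand, $\Psi(\widehat\lambda_0)=-wx/n$. On the segment from $\lambda^\circ$ to $\widehat\lambda_0$ all $g_i^\T l$, $i<n$, are $O_\prec(\kappa^{1/2})$, so $-\nabla\Psi\succeq I/2$ there w.h.p. Hence
\begin{equation}\label{loo}
\widehat\lambda_0=\lambda+wRx/n+O_\prec(\varepsilon^2).
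\end{equation}

Put $z=x^\T\lambda\prec\kappa^{1/2}$ and $h=x^\T Qx\prec\kappa$. By (\ref{cum}), $x^\T Rx/n-h\prec\zeta$. As $r^{1/2}\varepsilon^2\le\zeta$, (\ref{loo}) gives $w=f(z+hw)+O_\prec(\zeta)$. The map $w\mapsto f(z+hw)$ is a contraction near one, and therefore
\begin{equation}\label{wW}
w=W(z,h)+O_\prec(\zeta).
\end{equation}
From now on $W$ denotes a Taylor polynomial of the solution of (\ref{W}). Its degree is fixed, exceeds $2m+2$, and is large enough for (\ref{wW}) to remain true.

\emph{Step 2: conditional moments.} Let $\E_n$ denote expectation given $X_n$. Let $U_0$, $U_1$ and $U_2$ be the means of $W$, $\partial_zW$ and $W^2$ when $z$ is replaced by a $N(\mu^\T x,x^\T\Sigma x)$ variable and $h$ is held fixed. By (\ref{cum}), the conditional cumulants of $z$ of order $k\ge3$ are at most $Cn^{1-k}|x|^k\prec\zeta$. Moments are polynomials in cumulants, so (\ref{wW}) yields
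\begin{equation}\label{cond}
\E_nw=U_0+O_\prec(\zeta),\qquad \E_n\partial_zW=U_1+O_\prec(\zeta),\qquad \E_nw^2=U_2+O_\prec(\zeta).
\end{equation}

For a unit vector $u$, the moment--cumulant formula gives the finite sum
\[
\E_n\{Wu^\T(\lambda-\mu)\}=\sum_{k\ge1}\frac1{k!}\,\mathrm{cum}(u^\T\lambda,\underbrace{z,\ldots,z}_{k}\mid X_n)\,\E_n\partial_z^kW .
\]
Uniformly in $u$, the first term is $U_1u^\T\Sigma x+O_\prec(\varepsilon\zeta)$, and the $k$th is $O_\prec(\varepsilon^k)$. Note that $\varepsilon\zeta\le\varepsilon^2$. By the Cauchy--Schwarz inequality, (\ref{cum}), (\ref{wW}) and $w-1\prec\kappa^{1/2}$,
\[
\E_n\{(w-W)(\lambda-\mu)\}\prec\zeta n^{-1/2}=\varepsilon^2,
\]
\[
\E_n\{(w^2-1)(R/n-Q)x\}\prec\kappa^{1/2}n^{-3/2}r^{1/2}=\varepsilon^2 .
\]
Combining these bounds with (\ref{loo}), (\ref{cond}) and $\E_n(R/n-Q)=0$, and writing $\Delta=\Sigma-Q$, we obtain
\begin{equation}\label{Gam}
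\Gamma:=\E_n\{w(\widehat\lambda_0-\mu)\}=U_1\Delta x+(U_1+U_2)Qx+O_\prec(\varepsilon^2).
\end{equation}

\emph{Step 3: solving for $\mu$ and $\Delta$.} Let $\omega=|\mu|+|\Delta|_*$. By (\ref{cum}), $\omega\le C\kappa$, $|Q|_*\le C\kappa$ and $|Q-I/n|_*\le C\kappa^2$. The $U_j$ are fixed polynomials in $\mu^\T x$, $x^\T\Delta x$ and $h$. By (\ref{facts}), in every $L^q$ the first two variables are $O(\omega)$, while $h=O(\kappa)$ and $h=h_0(X_n)+O(\kappa^2)$. When the first two variables vanish, $U_0-1$ agrees with $D_1(h)$ through $h^{m+1}$, and $U_1+U_2$ agrees with $D_2(h)$ through $h^m$. Thus, in every $L^q$,
\begin{equation}\label{U}
\begin{gathered}
U_0=1-\mu^\T x+f_2\,x^\T\Delta x+a_1h_0^{m+1}+O(\kappa\omega+\kappa^{m+2}),\\
U_1=-1+O(\kappa),\qquad U_1+U_2=a_2h_0^m+O(\omega+\kappa^{m+1}).
\end{gathered}
\end{equation}

Let $\varrho=\kappa\omega+\kappa^{m+2}+\varepsilon$. The first two identities in (\ref{exch}) give $\E(\Gamma x^\T)=0$. The remainder in (\ref{Gam}) contributes $O(\varepsilon)$ to this matrix in nuclear norm. Hence (\ref{facts}) and (\ref{U}) give
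\begin{equation}\label{Del}
|\Delta-a_2\Xi/n|_*=O(\varrho).
\end{equation}
Similarly, $\E(wx)=0$, (\ref{cond}) and (\ref{U}) give
\begin{equation}\label{mu}
\mu=f_2P\{(g^\T\Delta g)g\}+a_1P(h_0^{m+1}g)+O(\varrho).
\end{equation}
By (\ref{facts}), $|\Xi/n|_*\le C\kappa^{m+1}$. So (\ref{Del}) and (\ref{mu}) imply $\omega\le C(\kappa^{m+1}+\kappa\omega+\varepsilon)$. Since $\kappa\to0$, we conclude that $\omega=O(\kappa^{m+1}+\varepsilon)$ and $\varrho=O(\kappa^{m+2}+\varepsilon)$.

Finally, the third identity in (\ref{exch}) reads
\[
s_n=\E\{\dot g(X_n)^\T\Gamma\}+\E\{w\dot g(X_n)\}^\T\mu+O(n^{-9}).
\]
We have $\|\E_nw-1\|_2=O(\kappa)$. Using (\ref{facts}), (\ref{Gam}) and (\ref{U}),
\[
s_n=G^\T\mu-P(\dot g^\T\Delta g)+a_2P(h_0^m\dot g^\T g)/n+O(\varrho).
\]
Insert (\ref{Del}) and (\ref{mu}). We have $f_2a_2=a_2$, because $a_2=0$ if $m=0$ and $f_2=1$ otherwise. Therefore $s_n$ equals the term in square brackets in (\ref{bm}) up to $O(\varrho)$, and that term is $O(\kappa^{m+1})$ by (\ref{facts}). Now (\ref{bs}) gives (\ref{bm}).

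The condition $r=o(n^{\gamma_m})$ is the same as $\kappa^{m+1}=o(n^{-1/2})$. So $\widehat\theta$ is efficient, and (\ref{lim}) follows from the proof of Theorem \ref{t1}. For infinite order, choose $m$ with $\gamma_m>1-\delta$. \hfill$\Box$

\subsection{Proof of Theorem \ref{t3}}

Let $(\widehat\theta,\widehat\lambda)$ be the stationary point in the oracle submodel, and let $G$ refer to that submodel. By Lemmas \ref{l1} and \ref{l2}, $|\widehat\theta-\theta_0|^2$ and $P_n|A\widehat\lambda|^2$ are $O_p(\kappa)$. Hence, with probability tending to one, the penalty on the coordinates in $\cS$ is constant near $\widehat\theta$. By Condition 6 and the Cauchy--Schwarz inequality,
\[
\max_{k\notin\cS}\big|P_n[f\{\widehat\lambda^\T g(\cdot;\widehat\theta)\}\,\widehat\lambda^\T\partial g(\cdot;\widehat\theta)/\partial\theta_k]\big|=O_p(\kappa^{1/2})=o_p(\pi).
\]
For small $v\in\R^p$, bound $\ell(\widehat\theta+v)$ from below by using the multiplier $\widehat\lambda+Gv_\cS$. Continuity of these partial derivatives and (\ref{saddle}) give
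\[
\ell(\widehat\theta+v)\ge\ell(\widehat\theta)+c_0|v_\cS|^2/4-(\pi/4)\sum_{k\notin\cS}|v_k| .
\]
For small $v$ the penalty increases by at least $(\pi/2)\sum_{k\notin\cS}|v_k|$. So $\widehat\theta$ is a strict local minimizer of (\ref{pen}). \hfill$\Box$

\subsection{Proof of Theorem \ref{t4}}

(i) Here $\dot g=G=(-1,0,\ldots,0)^\T$ and $h_0=\{1+(r-1)(1+\tau\eta)\}/n$. The matrix $\Xi$ is diagonal, with $\Xi_{11}=O(\kappa^m)$ and $\Xi_{jj}=\kappa^m\{\E(1+\tau\eta)^{m+1}+o(1)\}$ for $j\ge2$. The last term in square brackets in (\ref{bm}) is $O(\kappa^m/n)$. This and $r^{1/2}/n$ are both $o(\kappa^{m+1})$. Thus (\ref{exp}) and (\ref{bm}) give the claim with
\[
c_\rho(\tau)=a_1\E\{\eta(1+\tau\eta)^{m+1}\}+a_2\tau\,\E(1+\tau\eta)^{m+1}.
\]
This polynomial has $c_\rho'(0)=(m+1)a_1+a_2$ and $c_\rho(1)=2^m(a_1+a_2)$. If both vanished we would have $a_1=a_2=0$, using $a_2=0$ when $m=0$. That contradicts Proposition \ref{p2}.

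(ii) Put $t=\widehat\lambda^\T g(\cdot;\widehat\theta)$ and $w=f(t)$. Stationarity in $\theta$ forces the first coordinate of $\widehat\lambda$ to vanish. By uniqueness in Lemma \ref{l2}, the other coordinates form the multiplier for the last $r-1$ equations alone. In the rest of this part, $g$ denotes those $r-1$ functions.

We have $w=1$ whenever $\eta=-1$. So the equation $P_n\{w(\eta-\widehat\theta)\}=0$ gives
\[
\widehat\theta-\bar\eta=(1-\widehat\theta)P_n(w-1).
\]
For order at least two, $1/f(t)=1+t+t^3/3+O(|t|^5)$. Together with $P_n(wt)=0$, this gives
\[
P_n(w-1)=-\tfrac13P_n(t^3-t^4)+O_\prec(\kappa^{5/2}).
\]
Let $T=P(g^{\otimes3})$, so that $|T|_F^2=(r-1)^2$. The expansion of $P_n(t^3-t^4)$ starts in degree three with $P(g^\T\bar g)^3$, whose mean is $|T|_F^2/n^2$. Its part of degree four is
\[
(P_n-P)(g^\T\bar g)^3-P(g^\T\bar g)^4+3P\{(g^\T\bar g)^2g^\T\lambda_2\}.
\]
By the proof of Lemma \ref{l1}, the mean of each term is, up to $O(\kappa^3)$, the sum over the three pairings of its four centered averages. The first two terms give $3P|g|^4/n^2$ and its negative. The two parts of $\lambda_2$ give $3\{|P(|g|^2g)|^2+2|T|_F^2\}/n^2$ with opposite signs. So all pairings cancel.

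Terms of higher degree have mean $O(\kappa^3)$, and every term has variance $O(\kappa^2/n)=o(\kappa^4)$. Hence $P_n(t^3-t^4)=\kappa^2\{1+o_p(1)\}$. Since $\widehat\theta=o_p(1)$, the claim follows.

(iii) The equation $P_ng(\cdot;\theta)=0$ has a unique root. Together with $\lambda=0$ it is a stationary point that lies in $\cB$ w.h.p., so it equals $\widehat\theta$. The first coordinate of $\widehat\theta-\bar X$ is the sum of squares of the other coordinates of $\bar X$, which is distributed as $\chi^2_{p-1}/n$.

In all three cases the shift has a fixed sign and is at least of order $n^{-1/2}$. This gives the last assertion. \hfill$\Box$

\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{2pt}

Altonji, J. G. and Segal, L. M. (1996). Small-sample bias in GMM estimation of covariance structures. {\sl J. Bus. Econom. Statist.} {\bf14}, 353--366.

Bayati, M., Lelarge, M. and Montanari, A. (2015). Universality in polytope phase transitions and message passing algorithms. {\sl Ann. Appl. Probab.} {\bf25}, 753--822.

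Bean, D., Bickel, P. J., El Karoui, N. and Yu, B. (2013). Optimal M-estimation in high-dimensional regression. {\sl Proc. Natl. Acad. Sci. USA} {\bf110}, 14563--14568.

Bekker, P. A. (1994). Alternative approximations to the distributions of instrumental variable estimators. {\sl Econometrica} {\bf62}, 657--681.

Belloni, A., Chernozhukov, V., Chetverikov, D., Hansen, C. and Kato, K. (2018). High-dimensional econometrics and regularized GMM. arXiv:1806.01888.

Chamberlain, G. (1987). Asymptotic efficiency in estimation with conditional moment restrictions. {\sl J. Econometrics} {\bf34}, 305--334.

Chang, J., Chen, S. X. and Chen, X. (2015). High dimensional generalized empirical likelihood for moment restrictions with dependent data. {\sl J. Econometrics} {\bf185}, 283--304.

Chang, J., Chen, S. X., Tang, C. Y. and Wu, T. T. (2021). High-dimensional empirical likelihood inference. {\sl Biometrika} {\bf108}, 127--147.

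Chang, J., Tang, C. Y. and Wu, T. T. (2018). A new scope of penalized empirical likelihood with high-dimensional estimating equations. {\sl Ann. Statist.} {\bf46}, 3185--3216.

Chang, J., Tang, C. Y. and Zhu, Y. (2024). Bayesian penalized empirical likelihood and Markov chain Monte Carlo sampling. arXiv:2412.17354.

Demko, S., Moss, W. F. and Smith, P. W. (1984). Decay rates for inverses of band matrices. {\sl Math. Comp.} {\bf43}, 491--499.

Donald, S. G., Imbens, G. W. and Newey, W. K. (2003). Empirical likelihood estimation and consistent tests with conditional moment restrictions. {\sl J. Econometrics} {\bf117}, 55--93.

El Karoui, N., Bean, D., Bickel, P. J., Lim, C. and Yu, B. (2013). On robust regression with high-dimensional predictors. {\sl Proc. Natl. Acad. Sci. USA} {\bf110}, 14557--14562.

Fan, J. and Li, R. (2001). Variable selection via nonconcave penalized likelihood and its oracle properties. {\sl J. Amer. Statist. Assoc.} {\bf96}, 1348--1360.

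Hansen, L. P. (1982). Large sample properties of generalized method of moments estimators. {\sl Econometrica} {\bf50}, 1029--1054.

Katsevich, A. and Katsevich, A. (2026). High-dimensional Laplace asymptotics up to the concentration threshold. arXiv:2602.23151.

Leng, C. and Tang, C. Y. (2012). Penalized empirical likelihood and growing dimensional general estimating equations. {\sl Biometrika} {\bf99}, 703--716.

Leonov, V. P. and Shiryaev, A. N. (1959). On a method of calculation of semi-invariants. {\sl Theory Probab. Appl.} {\bf4}, 319--329.

Lin, L., Su, F., Mou, W., Ding, P. and Wainwright, M. J. (2024). When is it worthwhile to jackknife? Breaking the quadratic barrier for $Z$-estimators. arXiv:2411.02909.

Liu, N., Li, C., Gu, Y. and Liu, L. (2026). Stabilized higher-order influence functions: statistical theory of a class of bilinear forms. arXiv:2607.04743.

Newey, W. K. and Smith, R. J. (2004). Higher order properties of GMM and generalized empirical likelihood estimators. {\sl Econometrica} {\bf72}, 219--255.

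Newey, W. K. and Windmeijer, F. (2009). Generalized method of moments with many weak moment conditions. {\sl Econometrica} {\bf77}, 687--719.

Owen, A. B. (2001). {\sl Empirical Likelihood}. Chapman and Hall/CRC.

Peng, H. and Schick, A. (2018). Maximum empirical likelihood estimation and related topics. {\sl Electron. J. Stat.} {\bf12}, 2962--2994.

Portnoy, S. (1988). Asymptotic behavior of likelihood methods for exponential families when the number of parameters tends to infinity. {\sl Ann. Statist.} {\bf16}, 356--366.

Qin, J. and Lawless, J. (1994). Empirical likelihood and general estimating equations. {\sl Ann. Statist.} {\bf22}, 300--325.

van der Vaart, A. W. (1998). {\sl Asymptotic Statistics}. Cambridge University Press.
\par}

\section*{Supplementary Material}

\subsection*{Proof of Lemma \ref{l1}}

We first bound deterministic contractions, in which every vertex carries a tensor $PT$.

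\emph{Trees.} If $T$ is a local form, the vector $T(x)[b_1,\ldots,b_{j-1},\cdot]$ can be written as $\cA(x)^\T\phi(x)$ with $|\phi(x)|\le B(x)\prod_{l<j}|b_l|_x$. The pseudoinverse of $\cA(x)$ gives a measurable choice of $\phi$. By (\ref{basic}) and H\"older's inequality, for every $q$ there is $q''$ with
\[
\|PT[b_1,\ldots,b_{j-1},\cdot]\|_{(q)}\le C\prod_{l<j}\|b_l\|_{(q'')}.
\]
Apply this inequality and tameness repeatedly from the leaves towards a root, and apply H\"older's inequality at the root. It follows that a deterministic tree, with vectors $b_l$ in its free indices, is bounded by $C\prod_l\|b_l\|_{(q)}$ for some $q$. The same then holds for forests.

\emph{Graphs.} Consider such a contraction over a multigraph, with loops allowed. Let $c$ be its cycle rank, that is, the number of edges minus the number of vertices plus the number of components. Deleting $c$ suitable edges leaves a forest. Write the matrix on each deleted edge as $N=\E\{(N\xi)\xi^\T\}$, using independent standard normal vectors $\xi$. The contraction becomes the expectation of a forest with $2c$ additional inserted vectors. By (\ref{basic}), it is bounded by $Cr^c\prod_l\|b_l\|_{(q)}$.

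\emph{Cumulants.} In coordinates, each $Y_j$ is a linear combination of products of centered averages. The Leonov--Shiryaev formula states that the joint cumulant of $k$ products is a sum over those partitions of all the factors that link the $k$ products together. Each partition contributes the product of the joint cumulants of its blocks. We therefore sum over the partitions of the $\nu$ centered vertices that connect the $k$ trees.

Blocks of size one contribute zero. A block of size $j\ge2$ contributes $n^{1-j}$ times the joint cumulant of the corresponding tensors $T(X)$. Let $e$ be $\nu$ minus the number of blocks. The total factor is $n^{-e}$, and $e\ge\lceil\nu/2\rceil$. Merging the vertices within each block turns the $k$ trees into a connected multigraph of cycle rank $e-k+1\ge0$.

Now express each block cumulant through moments. Every resulting term is a deterministic contraction in which only some of these mergers are made. A merged vertex carries the expectation of a tensor product of local forms, and such a product is again a local form. A merger never lowers the cycle rank, so the graph of this term has cycle rank at most $e-k+1$. Its contribution is at most
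\[
Cn^{-e}r^{e-k+1}\prod_l\|b_l\|_{(q)}=Cn^{1-k}\kappa^{e-k+1}\prod_l\|b_l\|_{(q)} .
\]
There are boundedly many terms, which proves (i). Since $n^{-1}\le\kappa$, it follows that a scalar tree statistic of degree $\nu$ has $L^q$ norm $O(\kappa^{\nu/2})$ for every $q$.

For (ii), first let $Y$ be a vector. Then $|Y|^2$ is a scalar tree statistic of degree $2\nu$, which gives the bound on $\|Y\|_q$. For an integer $q$, the form $\prod_{l\le q}\{\cA(x)b_{2l-1}\}^\T\cA(x)b_{2l}$ is local. So $n^{-1}\sum_i|Y|_{X_i}^{2q}$ is a sum of two tree statistics of degree at least $2q\nu$, and $\E\max_i|Y|_{X_i}^{2q}\le Cn\kappa^{q\nu}$. If $Y$ is a matrix, (i) and (\ref{basic}) give
\[
\E|Y|^{2q}\le\E\,\mathrm{tr}(Y^\T Y)^q=\E\{\xi^\T(Y^\T Y)^q\xi\}\le Cr\kappa^{q\nu}.
\]
As $q$ is arbitrary, Markov's inequality completes the proof. \hfill$\Box$

\subsection*{Proof of Lemma \ref{l2}}

Let $T_k(x;\beta)$ be the $k$th derivative of $\beta=(v,\lambda)\mapsto\rho\{\lambda^\T g(x;\theta_0+v)\}$. By Condition 2 and the chain rule, there are a constant $c>0$ and functions $\widetilde B_k$ with bounded moments such that
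\begin{equation}\label{dom}
|T_k(x;\beta)[b_1,\ldots,b_k]|\le\widetilde B_k(x)\prod_l|b_l|_x\quad\text{whenever }B_0(x)|\beta|_x\le c.\tag{S.1}
\end{equation}
Thus $T_k=T_k(\cdot;0)$ is a local form, with $T_1=(0,g)$ and $PT_2=H$. Also $\max_iB_0(X_i)\prec1$, $\max_i\widetilde B_k(X_i)\prec1$ and $\max_i|\cA(X_i)|\prec r^{1/2}$. In particular, w.h.p.\ (\ref{dom}) applies to all observations and all $\beta\in\cB$.

(i) Lemma \ref{l1}(ii) gives $|(P_n-P)T_2|\prec\kappa^{1/2}$ and $|P_n(\cA^\T\cA)|\prec1$. By (\ref{dom}), for $\beta\in\cB$,
\[
|\nabla^2M_n(\beta)-P_nT_2|\le n^{-\delta/8}\max_i\widetilde B_3(X_i)\,|P_n(\cA^\T\cA)| .
\]
This proves (i).

(ii) Fix a large integer $N$. Let $F$ be the Taylor polynomial of degree $N$ of $\nabla M_n$ at zero, and put
\[
\Phi(\beta)=\beta-H^{-1}F(\beta)=-H^{-1}\Big\{(P_n-P)T_1+(P_n-P)T_2[\beta,\cdot]+\sum_{k=2}^N\frac{P_nT_{k+1}[\beta,\ldots,\beta,\cdot]}{k!}\Big\}.
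\]
Define $\beta^{(0)}=0$ and $\beta^{(j+1)}=\Phi(\beta^{(j)})$. Each iterate is a tree sum whose terms have degree at least one. By multilinearity, every term of $\Phi(\beta^{(j)})-\Phi(\beta^{(j-1)})$ contains the factor $\beta^{(j)}-\beta^{(j-1)}$ and at least one further factor of positive degree. By induction, $\beta^{(j+1)}-\beta^{(j)}$ is a tree sum whose terms have degree at least $j+1$. The parts of degrees one and two can therefore be read off from the first two iterates.

Let $\widetilde\beta=\beta^{(N)}$. Lemma \ref{l1}(ii) gives $\max_i|\widetilde\beta|_{X_i}\prec\kappa^{1/2}$ and $F(\widetilde\beta)=-H(\beta^{(N+1)}-\beta^{(N)})\prec\kappa^{(N+1)/2}$. Bounding the Taylor remainder by (\ref{dom}), we get
\[
\nabla M_n(\widetilde\beta)\prec r^{1/2}\kappa^{(N+1)/2}\le n^{-D}
\]
for any prescribed $D\ge2$, if $N$ is large enough.

By (i), w.h.p.\ the map $\beta\mapsto\beta-H^{-1}\nabla M_n(\beta)$ has Lipschitz constant at most $1/2$ on $\cB$, so it has at most one fixed point there. W.h.p.\ the Euclidean ball of radius $1/n$ around $\widetilde\beta$ lies in $\cB$ and is mapped into itself. Hence a fixed point $\widehat\beta$ exists, and $\widehat\beta-\widetilde\beta\prec n^{-D}$. The same argument with $v$ frozen at zero and $H$ replaced by $-I$ gives $\widehat\lambda_0$. It also covers a model with no parameter.

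(iii) Replace $\nabla M_n$ and $\nabla^2M_n$ by their Taylor polynomials of degree $N$ at zero. By (\ref{dom}), the errors are $O_\prec(r\kappa^{(N+1)/2})$ uniformly on the segment from $\widehat\beta_0$ to $\widehat\beta$. Substitute sufficiently accurate tree sums for $\widehat\beta_0$ and $\widehat\beta$, and integrate the resulting polynomial in $t$. This shows that $S=\nabla_vM_n(\widehat\beta_0)$ and $E=\bar H-H$ are expandable, with terms of degree at least one. By Lemma \ref{l1}(ii), $|E|\prec\kappa^{1/2}$. Hence
\[
\bar H^{-1}=\sum_{j=0}^N(-H^{-1}E)^jH^{-1}+O_\prec(\kappa^{(N+1)/2}),
\]
so $\bar H^{-1}$ is expandable and its part of degree zero is $H^{-1}$. The same Neumann series applies to $-\nabla_\lambda^2M_n(\widehat\beta_0)$, with $I$ in place of $H$. \hfill$\Box$

\end{document}
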